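\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\e}{\varepsilon}
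\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\rel}{\mathrm{rel}}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\off}{off}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\sgn}{sgn}

\title[Expanding Horocycle Arcs and Twist Tori]{Equidistribution of Expanding Horocycle Arcs and Twist Tori on Moduli Spaces of Abelian Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $x$ be any translation surface. We prove that the arcs $\{g_tu(s)x:0\le s\le1\}$ equidistribute in the $\mathrm{SL}_2(\R)$-orbit closure of $x$ as $t\to\infty$, with no average over $t$ and no exceptional times. This confirms a conjecture of Forni. It follows that the expanding twist tori of every horizontally periodic surface equidistribute. Chaika and Khalil had obtained density, or full support of the limit measures, for certain Veech surfaces. We also deduce Mirzakhani's twist torus conjecture, and exact quadratic asymptotics for the numbers of saddle connections and cylinders on every translation surface.
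\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study horocycle arcs, and the tori they foliate, as they are pushed by the Teichm\"uller geodesic flow. Theorems~\ref{thm:A} and~\ref{thm:B} show that both equidistribute along all times. The proof follows the entropy of a limit measure in the directions transverse to $\mathrm{SL}_2(\R)$-orbits. Its main components are a non-concentration estimate (Proposition~\ref{prop:walls}), an inverse theorem for projections (Theorem~\ref{thm:inverse}), and a monotonicity property of this entropy (Proposition~\ref{prop:profile}).

\subsection{Horocycle arcs and twist tori}
The group $G=\mathrm{SL}_2(\R)$ acts on each stratum of unit area translation surfaces. Put
\[
g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u(s)=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad A=\{g_t\},\qquad U=\{u(s)\}.
\]
By Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, each orbit closure $\M=\overline{Gx}$ is an affine invariant submanifold, and it is the support of a unique ergodic $G$-invariant probability measure $\mu_\M$.

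A horizontally periodic surface $(M,\omega)$ is a union of horizontal cylinders. Shearing these independently sweeps out its \emph{twist torus} $\T(\omega)$, whose Lebesgue probability measure $\mu_\T$ is $U$-invariant.

\subsection{Motivating conjectures and earlier work}
The measures $\int_0^1\delta_{g_tu(s)x}\,ds$ converge to $\mu_{\overline{Gx}}$ after averaging in $t$ \cite{EMM}. Forni deduced convergence outside a set of times of density zero, and conjectured that this set can be taken empty \cite[Conjecture 1.4]{Fo2}. Beyond closed orbits, this was known for branched covers of Veech surfaces \cite{EMS,EMW}, for the eigenform loci in genus two \cite{BSW}, and for loci of rank one with one-dimensional Rel, possibly with marked points added \cite{CWY}. All of these have rank one.

Chaika and Khalil \cite{CK} improved ``density zero'' to ``Banach density zero''. They also asked whether $(g_t)_*\mu_\T$ converges to the affine measure of $\overline{G\cdot\T(\omega)}$ \cite[Problem 1.1]{CK}, and proved two results towards this when $(M,\omega)$ is a Veech surface. The tori become dense if no orbit closure lies strictly between $G\omega$ and $\overline{G\cdot\T(\omega)}$. All limit measures have full support if some pseudo-Anosov element acts trivially on the balanced cylinder space.

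The corresponding question for hyperbolic surfaces is Mirzakhani's twist torus conjecture. Calderon and Farre \cite{CF} reduced it to the flat question and proved it outside a set of times of density zero.

\subsection{Main results}

\begin{mainthm}\label{thm:A}
Let $x$ be a unit area translation surface and $\M=\overline{Gx}$. Then
\[
\lim_{t\to\infty}\int_0^1\psi(g_tu(s)x)\,ds=\int\psi\,d\mu_\M\qquad\text{for all }\psi\in C_c(\M).
\]
More generally, $\int_0^1\delta_{g_{t_j}u(s)x_j}\,ds\to\mu_\M$ whenever $x_j\to x$ in $\M$ and $t_j\to\infty$.
\end{mainthm}

The next result strengthens the conclusions of Theorems A and B of \cite{CK} to equidistribution. It needs none of their Veech, primitivity or monodromy hypotheses.

\begin{mainthm}\label{thm:B}
Let $(M,\omega)$ be any horizontally periodic surface of unit area, and let $\M=\overline{G\cdot\T(\omega)}$. Then $\M$ is an orbit closure and $(g_t)_*\mu_\T\to\mu_\M$ as $t\to\infty$.
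\end{mainthm}

The reductions of Calderon--Farre \cite{CF} and Eskin--Masur \cite{EMa} now give the following.

\begin{cor}\label{cor:mirz}
Mirzakhani's twist torus conjecture \cite[Conjecture 1.1]{CF} holds. That is, fix a pants decomposition of a closed surface of genus $g\ge2$. As $L\to\infty$, the uniform measure on the torus of hyperbolic surfaces with all cuffs of length $L$ converges to $b_g^{-1}B(X)\,d\mathrm{vol}_{\mathrm{WP}}(X)$. Here $B(X)$ is the Thurston measure of the set of measured laminations of length at most one on $X$, and $b_g$ is its integral.
\end{cor}

\begin{cor}\label{cor:count}
On every translation surface, the number of saddle connections of length at most $R$ is asymptotic to $cR^2$ for some $c>0$. The same holds for cylinders, and hence for bands of periodic trajectories in every rational billiard.
\end{cor}

\subsection{Uniform convergence}
We also remove the exceptional times from \cite[Theorem 1.6]{CK}.

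\begin{thm}\label{thm:uniform}
Let $\M$ be an orbit closure, $\psi\in C_c(\M)$ and $\e>0$. There is a finite union $\cN$ of proper orbit closures in $\M$ such that, for each compact $K\subset\M\setminus\cN$ and all large $t$,
\[
\sup_{y\in K}\Big|\int_0^1\psi(g_tu(s)y)\,ds-\int\psi\,d\mu_\M\Big|<\e .
\]
\end{thm}

\subsection{Organization of the article and proof ideas}
Let $\nu$ be a limit of expanding arcs. Section~\ref{sec:key} uses the spectral gap to reduce Theorem~\ref{thm:A} to one statement: for some arbitrarily large $n$, the measure $g_{-n/10}\nu$ has almost full dimension at scale $e^{-n}$.

Section~\ref{sec:profile} proves this statement. On average over $n$, the dimension of $g_{tn}\nu$ at scale $e^{-n}$ is nondecreasing in $t$, by the cocycle estimates of Section~\ref{sec:cocycle}. It therefore stabilizes as $t\to-\infty$, and there the inequalities behind the monotonicity become equalities. By the inverse theorem of Section~\ref{sec:inverse}, equality forces either full dimension or concentration along $G$-orbits and Rel leaves. Section~\ref{sec:walls} excludes the second alternative using integrality of the monodromy. The remaining results are deduced in Section~\ref{sec:applications}.

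The scheme of positive dimension, dimension growth and spectral gap comes from homogeneous dynamics \cite{BFLM,LMW,BH1}. Its last step goes back to Venkatesh \cite{Ve}. Sanchez \cite{Sa} proved a version of that step for affine invariant submanifolds, with Forni's conjecture in view. Other borrowed ideas are credited where they are used.

\subsection{A further question}
Our argument uses compactness and invariant means, and gives no rate.

\begin{ques}
Is the convergence in Theorem~\ref{thm:A} exponentially fast when $x$ has algebraic periods?
\end{ques}

\section{Preliminaries and Notation}

Until Section~\ref{sec:applications} we fix $x$, $\M=\overline{Gx}$ and $\mu=\mu_\M$. We pass to a finite cover of the stratum which is a manifold and on which the zeros are labelled. We regard $\M$ as a connected, properly immersed manifold. The letters $c,C$ denote positive constants that may change from line to line.

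\subsection{Recurrence}
For the horocycle form of the following statements, see \cite[Lemma 3.5]{AAEKMU} and \cite[\S4.1]{CK}.

\begin{thm}[{\cite{EM}, \cite[Theorem 2.7, Propositions 2.13 and 2.16]{EMM}}]\label{thm:EMM}\leavevmode
\begin{enumerate}
\item There are countably many proper affine invariant submanifolds of $\M$. An $AU$-invariant probability measure on $\M$ that vanishes on all of them equals $\mu$.
\item Each finite union $\cN$ of them, possibly empty, has a \emph{Margulis function} $f:\M\setminus\cN\to[1,\infty)$. It is locally bounded, its sublevel sets are relatively compact in $\M\setminus\cN$, and $f(gy)\asymp f(y)$ for bounded $g$. There is $b_f$ such that for all $\e>0$ and $t\ge t_0(\e)$,
\[
\int_0^1f(g_tu(s)y)\,ds\le\e f(y)+b_f .
\]
\item If $O$ is open and $\mu(O)>1-\e$, there is such an $\cN$ with the following property. For compact $K\subset\M\setminus\cN$, $T\ge T_0(K)$ and $y\in K$,
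\[
\frac1T\int_0^T\!\!\int_0^1\mathbf 1_O(g_tu(s)y)\,ds\,dt\ge1-C\e .
\]
\end{enumerate}
\end{thm}

We set $f=\infty$ on $\cN$. The constant in (3) accounts for the finite cover.

\subsection{The Kontsevich--Zorich cocycle}
The cone over $\M$ is locally modelled on $\R^2\otimes\cT$ for a flat subbundle $\cT$ of real relative cohomology. Let $\Rel\subset\cT$ be the kernel of the map to absolute cohomology. This is a trivial flat bundle, and $\cT/\Rel$ is symplectic \cite{AEM}. Let $P_y\subset\cT_y$ be the tautological plane and $W_y\supset\Rel$ its symplectic complement. Set
\[
\bar W=W/\Rel,\qquad V=\R^2\otimes W,\qquad V^{\rel}=\R^2\otimes\Rel,\qquad \bar V=V/V^{\rel},
\]
\[
\dim\bar W=2r,\qquad \dim\Rel=k,\qquad D=\dim V=4r+2k .
\]
Thus $\M$ has rank $r+1$ and dimension $D+3$, and $V$ is an invariant complement to the $G$-orbits. An element $g$ acts on $V$ by $g$ tensored with parallel transport. A bar always denotes reduction modulo Rel. On $\R^2\otimes W=W\times W$ we put
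\[
\pi_s(w,w')=w+sw'.
\]

The bundle $\cT$ is defined over a totally real number field $\F$ \cite{Wr,Fi1}, so it has a conjugate $\cT^\sigma$ for each embedding $\sigma$ of $\F$. Classes with coefficients in the ring of integers of $\F$ form a flat lattice in $\bigoplus_\sigma\cT^\sigma$. The same holds in tensor constructions, and we call the lattice vectors \emph{integral}.

Let $\bG^\sigma$ be the group of automorphisms of $\cT^\sigma_y$ that preserve the intersection form and fix its kernel pointwise, and write $\bG=\bG^{\mathrm{id}}$. Let $\bL^\sigma=\bG^\sigma$ for $\sigma\ne\mathrm{id}$, and let
\[
\bL=\bL^{\mathrm{id}}=\mathrm{Stab}_{\bG}(P_y)\cong\mathrm{SL}_2\times\big(\mathrm{Sp}(\bar W)\ltimes\mathrm{Hom}(\bar W,\Rel)\big).
\]
These groups are connected and perfect. The frames of $\cT^\sigma$ adapted to this structure form a principal $\bL^\sigma$-bundle with a $G$-action. Each algebraic representation of $\bL^\sigma$ thus gives a continuous \emph{associated bundle}; examples are $W$, $V$ and $\bar V$.

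We use continuous Euclidean norms uniformly equivalent to those induced by the Avila--Gou\"ezel--Yoccoz norm. Then $g$ acts on each associated bundle with norm $O(\|g\|^C)$, and $g_t$ is $O(e^{2|t|})$-Lipschitz on $\M$ \cite[\S5]{AG}.

\begin{thm}\label{thm:inputs}\leavevmode
\begin{enumerate}
\item \cite[Theorem 1.2]{EFW} The algebraic hull of $\cT^\sigma$ is $\bL^\sigma$. Hence every measurable $G$-invariant subbundle of an associated bundle comes, almost everywhere, from a subrepresentation.
\item \cite{Fi2,Fo1} Neither $\cT/\Rel$ nor any of its conjugates has a zero Lyapunov exponent for $\mu$. The exponents of $\bar W$ lie in $(-1,1)$.
\item \cite{AG,Ra} The action of $G$ on $L^2_0(\mu)$ has a spectral gap. Hence matrix coefficients of smooth vectors are $O(\|g\|^{-c})$.
\end{enumerate}
\end{thm}

\subsection{Flow boxes and walls}
A \emph{flow box} at $y_0$ is a small, relatively compact chart $(h,z)\mapsto h\cdot\langle y_0+z\rangle$. Here $h\in G$ is near the identity, $z\in V_{y_0}$ is near $0$, and $\langle\cdot\rangle$ rescales to area one. The level sets of $z$ are pieces of $G$-orbits. At each point $y$ of the box, $dz:V_y\to V_{y_0}$ is an isomorphism preserving $V^{\rel}$. We fix a splitting and write $z=(z^{\rel},\bar z)$.

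A \emph{wall} in a flow box is a nonempty set $\{z\in z_0+\R^2\otimes W'\}$, where $W'\subset\Rel$ is a subspace other than $W$. Equivalently, it is the set of $y$ for which $P_y+W'$ equals a given proper subspace of $\cT_{y_0}$. Locally, the action of $G$ takes walls to walls.

\subsection{Entropy}
We write $H$ for Shannon entropy and $I$ for mutual information. The information function $\iota(X|Y)$ is minus the logarithm of the conditional probability of the observed value of $X$. We use three standard facts.
\begin{enumerate}
\item[(E1)] If $X$ takes at most $N(Y)$ values given $Y$, then $\E(\iota(X|Y)-\log N(Y))^+\le1$.
\item[(E2)] $\E|\iota(X|Y)-\iota(X|Y,Y')|\le I(X;Y'|Y)+2$.
\item[(E3)] If $X$ has law $\eta$ and lies in a set $S_Y$ determined by $Y$, then $I(X;Y)\ge-\E\log\eta(S_Y)$.
\end{enumerate}

For a random vector $Z$, let $[Z]_\ell$ be the dyadic cube of side $\asymp e^{-\ell}$ containing it. Put $H_\ell(Z)=H([Z]_\ell)$ and $\iota_\ell(Z)=\iota([Z]_\ell)$. A bi-Lipschitz change of coordinates changes $\iota_\ell$ by $O(1)$ in $L^1$. Unless stated otherwise, $s$ is uniform in $[0,1]$ and independent of everything else, and $\E_s$ averages over it. Since $\pi_s$ and $\pi_{s'}$ together determine a vector,
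\begin{equation}\label{eq:two}
H([\pi_sZ]_\ell,[\pi_{s'}Z]_\ell)\ge H_\ell(Z)-O\big(1+\big|\log|s-s'|\big|\big).
\end{equation}
In particular,
\begin{equation}\label{eq:half}
\E_sH_\ell(\pi_sZ)\ge\tfrac12H_\ell(Z)-O(1).
\end{equation}

\subsection{Standing notation}
A \emph{limit measure} is a weak-$*$ limit of measures $\int_0^1\delta_{g_{t_j}u(s)x_j}\,ds$ with $x_j\to x$ and $t_j\to\infty$. We fix one, $\nu$, and put $\nu_t=(g_t)_*\nu$ for $t\in\R$. Each $\nu_t$ is again a limit measure and is $U$-invariant. For every Margulis function $f$,
\begin{equation}\label{eq:tight}
\nu_t\big(\overline{\{f\le R\}}\big)\ge1-b_f/R\qquad\text{for all }t\in\R,\ R>0.
\end{equation}
So the $\nu_t$ form a tight family of probability measures.

Fix a locally finite partition of $\M$ into relatively compact Borel subsets of flow boxes. A random point with law $\rho$ then has an atom $Q$ and coordinates $(h,z)$. For $0\le a\le b$, define
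\[
[z]_{a,b}=([z^{\rel}]_a,[\bar z]_b),\qquad \cH(\rho;a,b)=H([z]_{a,b}\,|\,Q).
\]

All scales and time increments will be fixed multiples of a large parameter $n$. Altering a variable with $e^{O(n)}$ values on an event of probability $\e$ changes entropies by $O(\e n+1)$. By \eqref{eq:tight}, we may therefore argue as though our random points lie in a fixed compact set, and let constants depend on that set. The price is an error $o(n)$, uniform in $t$ and $s$.

To smooth $\nu_t$ along $G$-orbits, we use the random point
\begin{equation}\label{eq:Y}
Y=\zeta Y^0 .
\end{equation}
Here $Y^0$ has law $\nu_t$, and $\zeta$ is independent of $Y^0$ and Haar distributed in a small fixed ball about $1\in G$.

\begin{lem}\label{lem:smooth}
Let $(Q,h,z)$ be the coordinates of $Y$.
\begin{enumerate}
\item For $m\ge0$ and $s\in[0,1]$, the law $\rho$ of $g_mu(s)Y$ is an average of the measures $(g_mpg_{-m})_*\nu_{t+m}$. Here $p$ is a bounded random lower triangular matrix, with positive diagonal, whose law does not depend on $m$. Moreover $\cH(\rho;a,b)=\cH(\nu_{t+m};a,b)+o(n)$.
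\item If a discrete variable $\Omega$, together with $(Q,z)$, confines $h$ to a set of volume $O(e^{-3a_1})$, then $H(\Omega\,|\,Q,z)\ge3a_1-o(n)$.
\item $I([h]_{a_0};z\,|\,Q)=o(n)$, and $H([z]_{a,b}\,|\,Q,[h]_{a_0})=\cH(\nu_t;a,b)+o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u(s)\zeta=p\,u(s')$. The first assertion of (1) follows from $U$-invariance of $\nu_t$. Suppose two points differ by a bounded element of $G$, such as $g_mpg_{-m}$. Then their $z$-coordinates are related by one of $O(1)$ bi-Lipschitz maps preserving the foliation $\bar z=\mathrm{const}$. So their values of $(Q,[z]_{a,b})$ determine each other up to $O(1)$ choices, which completes (1).

Given $Y^0$ and $Q$, the coordinate $z$ takes $O(1)$ values. So on each atom the law of $(h,z)$ is at most a constant times the product of Haar measure and a probability measure. The conditional law of $h$ given $(Q,z)$ therefore has bounded average relative entropy with respect to Haar measure. This gives (2) and the first part of (3). The second part then follows from (1) with $m=s=0$.
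\end{proof}

\section{The Key Dimension Proposition and Proof of Theorem~\ref{thm:A}}\label{sec:key}

Sections~\ref{sec:cocycle}--\ref{sec:profile} prove the following statement, which is trivial if $D=0$.

\begin{prop}[Key Dimension Proposition]\label{prop:key}
$\displaystyle\limsup_{n\to\infty}n^{-1}\cH(\nu_{-n/10};n,n)=D$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:A} assuming Proposition~\ref{prop:key}]
We must show that $\nu=\mu$. Let $n\to\infty$ along a sequence realizing the upper limit, put $m=n/10$, and define $Y$ by \eqref{eq:Y} with $t=-m$. By Lemma~\ref{lem:smooth},
\[
H([h]_n,[z]_n\,|\,Q)\ge(D+3-o(1))n .
\]
By (E1), with probability $1-o(1)$ the cube of side $e^{-n}$ containing $Y$ has probability at most $e^{-(D+3-o(1))n}$.

Let $\psi\in C_c^\infty(\M)$, $\psi_0=\psi-\mu(\psi)$ and $\Psi(y)=\int_0^1\psi_0(g_mu(s)y)\,ds$. The function $\Psi$ is bounded and $O(e^{2m})$-Lipschitz. By Theorem~\ref{thm:inputs}(3),
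\[
\|\Psi\|_{L^2(\mu)}^2=\int_0^1\!\!\int_0^1\big\langle\psi_0\circ u(e^{2m}(s-s')),\psi_0\big\rangle\,ds\,ds'\ll e^{-cm}.
\]
Summing over cubes, we get for each compact $K$
\[
\E\big(|\Psi(Y)|\mathbf 1_K(Y)\big)\le o(1)+e^{o(n)}\|\Psi\|_{L^1(\mu)}+O(e^{2m-n})\longrightarrow0 .
\]
By tightness, $\E\Psi(Y)\to0$.

Now apply Lemma~\ref{lem:smooth}(1). As $m\to\infty$, the matrix $g_mpg_{-m}$ tends to the diagonal part of $p$. Since $\psi$ was arbitrary, $\mu$ is an average of the $U$-invariant probability measures $\nu_t$. By Moore's theorem $\mu$ is $U$-ergodic, so $\nu_t=\mu$ for some $t$. Hence $\nu=\mu$.
\end{proof}

\section{Uniform Estimates for the Cocycle}\label{sec:cocycle}

Since $\nu_t$ may a priori be singular to $\mu$, we need versions of the Oseledets theorem that are uniform on open sets. Related results are in \cite{CE,AAEKMU}.

\subsection{Slow subspaces are in general position}
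Let $\cE$ be a bundle associated with $\bL^\sigma$, and let $\lambda\in\R$. Let $S(y,g)\subset\cE_y$ be the \emph{slow space} of vectors $v$ with $\limsup_{t\to\infty}t^{-1}\log|g_tgv|<\lambda$. It does not change when $g$ is multiplied on the left by a lower triangular matrix. Let $\eta_y$ be its law for $g$ uniform in $\mathrm{SO}(2)$. The law of $S(y,u(s))$ is absolutely continuous with respect to $\eta_y$. The next argument is classical for random matrix products; see \cite{GM}.

\begin{lem}\label{lem:generic}
There is an irreducible $\bL^\sigma$-invariant real algebraic subset $X$ of a Grassmannian such that, for almost every $y$, the measure $\eta_y$ is carried by $X$ and vanishes on its proper algebraic subsets.
\end{lem}

\begin{proof}
The measure class of $\eta_y$ is $G$-equivariant. So the least dimension of an irreducible algebraic set charged by $\eta_y$ is almost surely constant. Distinct irreducible sets of this dimension meet in null sets. Hence their masses have a maximum $m(y)$, attained by finitely many of them.

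If $g$ is random with a positive bi-$\mathrm{SO}(2)$-invariant density, then $\eta_y=\E\,g^{-1}\eta_{gy}$. Thus $m(y)\le\E\,m(gy)$, and integrating over $\mu$ gives equality. So almost every $g$ takes maximizers at $y$ to maximizers at $gy$, and the union of the maximizers is equivariant.

The forms of each degree vanishing on this union make up an invariant subbundle. By Theorem~\ref{thm:inputs}(1), the union is a fixed $\bL^\sigma$-invariant set. Any component $X$ of it is invariant because $\bL^\sigma$ is connected. The event $S(y,1)\in X$ is $A$-invariant and has positive measure, so it has full measure.
\end{proof}

\subsection{Large deviations}
Put $\tau=\frac12\log2$ and $w_n=g_{n\tau}u(2^{-n}\lfloor2^ns\rfloor)$. This is a random walk with independent steps $g_\tau$ and $u(1)g_\tau$. For $n\tau\le t\le(n+1)\tau$ we have $g_tu(s)\in g_{[0,\tau]}u([0,1])w_n$. So Theorem~\ref{thm:EMM}(2) holds for the walk, after enlarging $b_f$.

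\begin{lem}\label{lem:LD}
Let $\mathcal Z\to\M$ be a $G$-equivariant bundle with compact fibres. Let $\varphi:G\times\mathcal Z\to\R$ be continuous, with $|\varphi(g,\xi)|\ll\log(2\|g\|)$ and $\varphi(gg',\xi)\ge\varphi(g,g'\xi)+\varphi(g',\xi)$. Suppose that for every $\e>0$ and almost every $y$,
\begin{equation}\label{eq:LDhyp}
\sup_{\xi\in\mathcal Z_y}\Leb\{s\in[-2,2]:\varphi(g_tu(s),\xi)\le(\lambda-\e)t\}\longrightarrow0\qquad(t\to\infty).
\end{equation}
Then for every $\e>0$ there are $c>0$ and a Margulis function $f$ such that
\[
\P\big(\varphi(w_n,\xi)\le(\lambda-\e)n\tau\big)\ll f(y)e^{-cn}\qquad\text{for all }y\in\M,\ \xi\in\mathcal Z_y .
\]
\end{lem}

\begin{proof}
Let $O$ be the set of $y$ for which the supremum in \eqref{eq:LDhyp} is less than $\e$ at $t=m\tau$. It is open, and we choose $m>1/\e$ with $\mu(O)>1-\e$. If $g_{[0,\tau]}u([0,1])y$ meets $O$, then $\E\varphi(w_m,\xi)\ge(\lambda-C\e)m\tau$ for all $\xi\in\mathcal Z_y$.

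Take $\cN$ from Theorem~\ref{thm:EMM}(3), and let $f$ be its Margulis function. Put $\Lambda=4^{1/\e}$ and $R=2\Lambda^2b_f$. Superadditivity gives
\[
\varphi(w_L,\xi)\ge\frac1m\sum_{n<L}\varphi(w_{n+m}w_n^{-1},w_n\xi)-O(m).
\]
So we can fix $L$ such that $\E\varphi(w_L,\xi)\ge(\lambda-C\e)L\tau$ whenever $f(y)\le R$, and such that $\E f(w_Ly)\le f(y)/\Lambda+b_f$ for all $y$.

The function $f_1=1+\Lambda f/R$ satisfies $\Lambda^{\mathbf 1_{f>R}}f_1\le1+2\Lambda^2f/R$, and the mean of the right side at $w_Ly$ is at most $2f_1(y)$. Hence the number $J$ of indices $1\le i\le n$ with $f(w_{iL}y)>R$ satisfies $\E\Lambda^J\le2^nf_1(y)$. Thus $\P(J>\e n)\le2^{-n}f_1(y)$. Azuma's inequality for the bounded increments of $\varphi$ over blocks of length $L$ now gives the claim, with $C\e$ in place of $\e$.
\end{proof}

\begin{cor}\label{cor:LD}
Let $\cE$ be an associated bundle, and $\cE^0$ its subbundle of $\bL^\sigma$-fixed vectors.
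\begin{enumerate}
\item There are $\kappa,c>0$ and a Margulis function $f$ such that $\P(|w_nv|\le e^{3\kappa n}|v|)\ll f(y)e^{-cn}$ for all nonzero $v\in(\cE/\cE^0)_y$.
\item For each $\e>0$ there are $c$ and $f$ with the following property. Outside an event of probability $O(f(y)e^{-cn})$, the logarithms of the singular values of $w_n$ on $\cE_y$ are within $\e n$ of $n\tau$ times the Lyapunov exponents.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\cE^{<\lambda}$ be the largest invariant subbundle all of whose exponents are less than $\lambda$. Apply Lemma~\ref{lem:generic} to $\cE/\cE^{<\lambda}$. A given vector lies in the slow space with $\eta_y$-probability $0$ or $1$. The vectors with probability $1$ form an invariant subbundle with exponents less than $\lambda$, which must be zero. By compactness of the unit sphere,
\[
\sup_{|v|=1}\Leb\{s\in[-2,2]:\dist(v,S(y,u(s)))\le\delta\}\longrightarrow0\qquad(\delta\to0).
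\]
The Oseledets theorem now gives \eqref{eq:LDhyp} for $\varphi(g,v)=\log(|gv|/|v|)$ on the projectivization of $\cE/\cE^{<\lambda}$.

A nontrivial irreducible representation of $\bL^\sigma$ is nontrivial on one of the simple factors, so it has a positive exponent by Theorem~\ref{thm:inputs}(2). For small $\lambda>0$, all composition factors of $\cE^{<\lambda}$ are therefore trivial. Since $\bL^\sigma$ is perfect, $\cE^{<\lambda}=\cE^0$. This proves (1).

For (2), let $\lambda$ be the top exponent of $\wedge^i\cE$. Applying the first paragraph to $\wedge^i\cE$ bounds $\|\wedge^iw_n\|$ from below. Applying Lemma~\ref{lem:LD} to $\varphi(g,y)=-\log\|\wedge^ig\|_y$ bounds it from above.
\end{proof}

\subsection{Projections along slow subspaces}
The next lemma is an entropy form of the subcritical projection theorems of B\'enard--He and Lin \cite{BH1,BH2,Lin}. The use of submodularity for this purpose is theirs.

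\begin{lem}\label{lem:subcritical}
Let $r\ge1$, and let $X$ be an irreducible $\bL$-invariant algebraic family of subspaces of $\bar V$ of codimension $\theta\dim\bar V$. Let $\eta$ be a probability measure on $X$ that vanishes on proper algebraic subsets, and let $\e>0$. For all probability measures $\eta'$ on $X$ weakly close enough to $\eta$, all random vectors $Z$ in the unit ball, and all $\ell\ge0$,
\[
\int H_\ell(Z\bmod S)\,d\eta'(S)\ge\theta H_\ell(Z)-\e\ell-O_{\eta,\e}(1).
\]
\end{lem}

\begin{proof}
For any subspace $S$ put $\Phi(S)=H_\ell(Z\bmod S)-\frac{\operatorname{codim}S}{\dim\bar V}H_\ell(Z)$. Submodularity of entropy gives
\begin{equation}\label{eq:submod}
\Phi(S)+\Phi(S')\ge\Phi(S+S')+\Phi(S\cap S')-O(1).
\end{equation}
The constant is locally bounded on the set of pairs with a given value of $\dim(S\cap S')$.

For a word $\alpha\in\{+,\cap\}^q$, define a random subspace $S_\alpha$ recursively. The subspace $S_\emptyset$ has law $\eta$. The subspaces $S_{\alpha+}$ and $S_{\alpha\cap}$ are the sum and the intersection of two independent copies of $S_\alpha$. Then $S_\alpha$ is an $\bL$-equivariant rational function on the irreducible set $X^{2^q}$. It is continuous, of constant dimension $d_\alpha$, on a Zariski open set of full measure.

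We have $d_{\alpha+}+d_{\alpha\cap}=2d_\alpha$. Also $d_{\alpha+}>d_\alpha$ unless $S_\alpha$ is constant, and in that case $S_\alpha$ is $0$ or $\bar V$, because $\bar V$ is irreducible. For a random word, $d_\alpha$ is thus a bounded integer martingale that is absorbed at $0$ or $\dim\bar V$. Fix $q$ such that all but a proportion $\e$ of the words are absorbed.

Now $\Phi(0)=\Phi(\bar V)=0$ and $|\Phi|\ll\ell+1$. The constants in \eqref{eq:submod} are bounded on an open subset of $X^{2^q}$ of measure greater than $1-\e$. This lower bound on the measure persists for $\eta'$ near $\eta$. Applying \eqref{eq:submod} $q$ times gives $\int\Phi\,d\eta'\ge-C\e\ell-O(1)$.
\end{proof}

Assume $r\ge1$, and let $\chi_1>\dots>\chi_p$ be the distinct exponents of $V$. They have the form $\pm1+\lambda$ with $\lambda$ an exponent of $W$. Let $S_j=S_j(y,u(s))\subset V_y$ be the space of vectors of exponent less than $\chi_j$, so that $S_p=0$. Its image $\bar S_j$ is the corresponding slow space of $\bar V$. Put
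\[
\theta_j=\frac{\operatorname{codim}\bar S_j}{4r},\qquad
\theta_j'=\begin{cases}0&\text{if }\chi_j>1,\\ 1/2&\text{if }-1<\chi_j\le1,\\ 1&\text{if }\chi_j\le-1.\end{cases}
\]
In these three cases $S_j\cap V^{\rel}$ is $V^{\rel}$, $V^{\rel}\cap\ker\pi_s$ and $0$ respectively.

Let $E_s\subset W_y$ be the space of vectors of negative exponent. It projects isomorphically onto a Lagrangian in $\bar W_y$. By Theorem~\ref{thm:inputs}(2),
\begin{equation}\label{eq:twoindices}
\begin{aligned}
\chi_j>0>\chi_{j+1}&\ \Longrightarrow\ S_j=\ker\pi_s,&&\theta_j=\theta_j'=\tfrac12,\\
\chi_j\ge1>\chi_{j+1}&\ \Longrightarrow\ S_j=\pi_s^{-1}E_s,&&\theta_j=\tfrac14,\ \text{ and }\theta_j'=\tfrac12\text{ if }k>0 .
\end{aligned}
\end{equation}

We call a family $(E_s)$ of $r$-dimensional subspaces of $W$ \emph{$(\e,C)$-transverse} if the following holds. For each subspace $W'\supset\Rel$ of codimension $r$ and each unit functional $\phi$ on $W$, with probability at least $1-\e$, the least angle between $E_s$ and $W'$ and the norm of $\phi|_{E_s}$ are both at least $1/C$.

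\begin{prop}\label{prop:good}
Let $r\ge1$ and $\e>0$. There are $C_\e$ and an open set $O$ with $\mu(O)>1-\e$ such that the following hold for almost every $y\in O$ and all $j$.
\begin{enumerate}
\item For $s$ outside a set of measure $\e$, all $m\ge0$ and all $v\in V_y$,
\[
\dist(v,S_j)\le C_\e e^{-(\chi_j-\e)m}|g_mu(s)v| .
\]
The same holds in $\bar V_y$ with $\bar S_j$.
\item For every random vector $Z$ in the unit ball of $V_y$ and every $\ell\ge0$,
\begin{align}
\E_sH_\ell(\bar Z\bmod\bar S_j)&\ge\theta_jH_\ell(\bar Z)-\e\ell-C_\e,\label{eq:subbar}\\
\E_sH_\ell(Z\bmod S_j)&\ge\theta_jH_\ell(\bar Z)+\theta_j'\big(H_\ell(Z)-H_\ell(\bar Z)\big)-\e\ell-C_\e.\label{eq:subfull}
\end{align}
\item The family $(E_s)$ is $(\e,C_\e)$-transverse.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove the statements near almost every point $y_0$. Apply Corollary~\ref{cor:LD}(2) with some $\e'$ much smaller than $\e$ and than the gaps between exponents. We may assume that $f$ is bounded near $y_0$. Then, outside an event of probability $O(e^{-cn_1})$, the singular values of $w_n$ are controlled for all $n\ge n_1$.

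Let $S_j^{(n)}$ be the span of the singular directions of $w_n$ with exponent below $\chi_j$, and put $d_j(n)=\dist(v,S_j^{(n)})$. As in the usual proof of the Oseledets theorem, boundedness of the steps gives
\[
d_j(n+1)\le d_j(n)+C\sum_{i>j}e^{-(\chi_j-\chi_i-C\e')n\tau}d_i(n).
\]
Also $d_j(n)\le e^{-(\chi_j-C\e')n\tau}|w_nv|$, and $S_j^{(n)}$ is within $O(e^{-cn})$ of $S_j$. Downward induction on $j$ gives (1). The argument in $\bar V$ is the same.

Trivialize the principal bundle continuously near $y_0$. For fixed $n$ the cocycle $w_n$ is continuous in $y$. So the last estimate shows that $S_j(y,u(s))\to S_j(y_0,u(s))$ in probability, as $y\to y_0$ in a set of full measure. All these subspaces lie in the set $X$ given by Lemma~\ref{lem:generic}. The same is true of $\bar S_j$ and $E_s$. Lemma~\ref{lem:subcritical} now gives \eqref{eq:subbar} near $y_0$.

For \eqref{eq:subfull}, start from
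\[
H_\ell(Z\bmod S_j)\ge H_\ell(\bar Z\bmod\bar S_j)+H\big([Z\bmod S_j]_\ell\,\big|\,[\bar Z]_\ell\big)-O(1).
\]
In the last term we may replace $S_j$ by $S_j\cap V^{\rel}$. The error is locally bounded on the open subset of $X$ where this intersection has minimal dimension, and that subset has full measure. Then apply \eqref{eq:subbar} and \eqref{eq:half}.

Finally, $\bL$ acts transitively on the subspaces of $W$ that project isomorphically onto Lagrangians. These subspaces span $W$. Moreover every $r$-dimensional subspace of $\bar W$ has a Lagrangian complement, as one sees in an adapted symplectic basis. By Lemma~\ref{lem:generic}, the events $E_s\subset\ker\phi$ and $E_s\cap W'\ne0$ are thus null at $y_0$. Compactness of the set of pairs $(W',\phi)$ gives (3) near $y_0$.
\end{proof}

\section{Non-concentration Near Walls}\label{sec:walls}

This section supplies the initial positive dimension.

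\begin{prop}\label{prop:walls}
There is $c_0>0$ with the following property. For each flow box, each $t\in\R$ and each $\delta>0$, the $\delta$-neighbourhood of any wall has $\nu_t$-measure $O(\delta^{c_0})$. The implied constant depends only on the flow box. The same bound holds for the law of the point $Y$ in \eqref{eq:Y}.
\end{prop}

The proof is in the spirit of the closing lemmas of \cite{EMV}. Trajectories ending near a wall all shorten one integral vector, and we first show that this is unlikely.

\subsection{Integral vectors}
Let $d=\dim\cT$ and $1\le q\le d^2$, and put $\cE=\bigoplus_\sigma\wedge^q\big((\cT^\sigma)^{\oplus d}\big)$. Let $\cE^0$ be the sum of the fixed subbundles of the summands. For $v\in\cE$, write $\hat v$ for its image in $\cE/\cE^0$ and $v^0$ for its orthogonal projection to $\cE^0$. The bundle $\cE^0$ is canonically trivial, so it has a continuous $G$-invariant norm $|\cdot|_0$.

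Call an integral vector \emph{movable} if its component for $\sigma=\mathrm{id}$ is not fixed by $\bG$. This property is preserved by parallel transport.

\begin{lem}\label{lem:movable}
Every movable $v\in\cE_x$ has $\hat v\ne0$.
\end{lem}

\begin{proof}
Suppose that $\hat v=0$. Consider the pairs $(y,v')$ with $v'\in\cE^0_y$ movable and $|v'|_0=|v|_0$. They form a closed $G$-invariant set which is proper over $\M$. Its image contains $x$, so it is all of $\M$.

Only finitely many $v'$ occur over a flow box. One of them therefore lies in $\cE_y^0$ for an open set of $y$. Its identity component is then fixed by the stabilizers of an open set of symplectic planes, and so, by Zariski density, by all conjugates of $\bL$ in $\bG$. These conjugates generate $\bG$, a contradiction.
\end{proof}

Let $y_n=w_nx'$ be the walk started at a point $x'$ near $x$.

\begin{lem}\label{lem:integral}
There is $C_1$ such that the following holds for $R\ge2$ and integers $T\ge C_1\log R$, once $N$ is large enough and $x'$ is close enough to $x$. Let an $\F$-line in $\cE_{y_{N-T}}$ be chosen as a function of the first $N-T$ steps. Then the probability that it contains a movable vector whose transport to $y_N$ has norm at most $R$ is $O(1/R)$.
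\end{lem}

\begin{proof}
Take $\kappa,c,f$ from Corollary~\ref{cor:LD}(1), valid for all $\sigma$. The means $\E f(y_n)$ are uniformly bounded. By the Margulis inequality, each $y$ is moved into a fixed compact set by some $g$ with $\|g\|\ll f(y)^C$. It follows that $|\cdot|_0$ and $|\cdot|$ agree on $\cE_y^0$ up to a factor $O(f(y)^C)$. It also follows that $\cE_y$ has $O((R'f(y))^C)$ integral vectors of norm at most $R'$, for $R'\ge1$.

Fix $\e>0$ small in terms of these constants. Let $v$ be a vector as in the statement, and let $v_n$ be its transport to $y_n$. We discard two events.
\begin{enumerate}
\item[(a)] $f(y_n)>e^{\e(T+N-n)}$ for some $n\le N$. This has probability $O(e^{-\e T})$.
\item[(b)] $|\hat v_N^\sigma|<|\hat v_n^\sigma|$ for some $\sigma$ and some $n\in[N-T,N-\e T]$. This event depends on $v$ only through its $\F$-line, which is known at time $n$. By Corollary~\ref{cor:LD}(1), it has probability $O(e^{-c\e T})$.
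\end{enumerate}
On what remains, $|\hat v_n|\ll Re^{C\e T}$ for $N-T\le n\le N$.

Let $n$ be the largest integer in $[0,N-T]$ with $|\hat v_n|\ge e^{-\kappa(N-n)}$, and put $n=0$ if there is none. Then $|\hat v_i|\ll e^{-\kappa(N-i)}$ for $n\le i<N-T$. In one step, $|v_i^0|_0$ changes by $O(f(y_i)^C|\hat v_i|)$. Summing from $n$ to $N$ gives
\begin{equation}\label{eq:height}
|v_n|\ll Re^{C\e T}f(y_n)^C .
\end{equation}

Suppose there is no such integer. Then \eqref{eq:height} confines $v_0$ to a finite set independent of $N$ and $x'$, while $|\hat v_0|<e^{-\kappa N}$. For large $N$ and $x'$ near $x$, this contradicts Lemma~\ref{lem:movable}.

So $n$ exists. Put $l=N-n\ge T$. By \eqref{eq:height}, $v_n$ is one of $O(R^Ce^{C\e l})$ integral vectors at $y_n$. If $C_1$ is large, the largest component of $\hat v_n$ grows by a factor at most $CRe^{\kappa l}\le e^{3\kappa l}$ over the next $l$ steps. For each candidate, this has conditional probability $O(e^{2\e l-cl})$. Summing over candidates and over $l\ge T$ gives $O(R^Ce^{-cT/2})$. This bound and those in (a) and (b) are $O(1/R)$ when $C_1$ is large.
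\end{proof}

\subsection{Proof of Proposition~\ref{prop:walls}}
Bounded elements of $G$ move the $\delta$-neighbourhood of a wall into $O(\delta)$-neighbourhoods of $O(1)$ walls. So it suffices to bound the probability that $y_N$ is $\delta$-close to a given wall, in the limit $N\to\infty$, $x'\to x$. We may assume that $\delta$ is small.

Identify the fibres of $\cT$ over the flow box, and write the wall as $\{y:P_y+W'=E\}$. For an endomorphism $\gamma$ of $\cT$, let $\off(\gamma)$ be the norm of the induced map $E\to\cT/E$. Then
\[
\off(\gamma\gamma')\le\off(\gamma)\|\gamma'\|+\|\gamma\|\off(\gamma').
\]
Let $\Lambda(R)$ be the set of monodromy matrices $\gamma$ with $\off(\gamma)\le\delta R^2$ and $\|\gamma^\sigma\|\le R$ for all $\sigma$. Let $\cA(R)$ be its $\F$-span, which contains the identity. For $R\ge2$ and $J\ge1$ we have $\Lambda(R^J)\Lambda(R)\subset\Lambda(R^{J+1})$.

We will fix $J$ large and then $c_0$ small, both depending only on $\M$. Counting dimensions, we find $R=\delta^{-c_0(J+1)^i}$ with $0\le i<d^2$ such that $\cA:=\cA(R)=\cA(R^{J+1})$. Then
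\begin{equation}\label{eq:stable}
\gamma\cA=\cA\qquad\text{for all }\gamma\in\Lambda(R^J).
\end{equation}
Choose a basis $\gamma_1,\dots,\gamma_q\in\Lambda(R)$ of $\cA$. Evaluation on an integral basis identifies $\mathrm{End}(\cT)$ with $\cT^{\oplus d}$. Then $v=\gamma_1\wedge\dots\wedge\gamma_q$ is a nonzero integral vector in $\cE$ of norm $O(R^{d^2})$. Taking the field norm of a nonzero coordinate gives $|v^{\mathrm{id}}|\gg R^{-C}$. By Cramer's rule, every $\gamma$ in the real span of $\cA$ satisfies
\[
\off(\gamma)\ll\delta R^C\|\gamma\|\le\delta^{1/2}\|\gamma\|,
\]
provided $c_0$ is small.

We claim that $v$ is movable. Otherwise the real span of $\cA$ is invariant under left multiplication by $\bG$, so it contains $\bG$. But $E$ ranges over a compact family of proper subspaces, each of which contains a symplectic plane and so is not $\bG$-invariant. This contradicts the last bound for small $\delta$.

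Let $T=\lceil C_1(d^2+1)\log R\rceil$ and fix the first $N-T$ steps. Consider two continuations that end $\delta$-close to the wall, at points $y$ and $y'$. Let $\Pi$ and $\Pi'$ be the parallel transports along them. The monodromy matrix $\gamma=\Pi\Pi'^{-1}$ takes $P_{y'}+W'$ to $P_y+W'$, so $\off(\gamma)\ll\delta\|\gamma\|$. All its conjugates have norm $O(e^{CT})$. So $\gamma\in\Lambda(R^J)$ if $J$ is large.

By \eqref{eq:stable}, the $\F$-line through $\Pi^{-1}v$ is therefore the same for all such continuations. Lemma~\ref{lem:integral}, applied with $R^{d^2+1}$, bounds the probability by $O(1/R)=O(\delta^{c_0})$.\qed

\section{An Inverse Theorem for Projections}\label{sec:inverse}

We now describe the case of near equality in \eqref{eq:half}. Results of this type go back to Bourgain's projection theorem \cite{Bo} and, for entropy, to Hochman \cite{Ho}. Here $s$ is Lebesgue distributed, which permits a short direct proof.

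In this section $W$ is a Euclidean space of dimension $d$, and $\delta=e^{-\ell}$. For a bounded set $B$, let $v(B)$ be the logarithm of its $\delta$-covering number.

\begin{thm}\label{thm:inverse}
Let $0<\e<1$ and $\ell\ge\ell_0(\e,d)$. Let $Z$ be a random vector in the unit ball of $W\times W$ with
\begin{equation}\label{eq:tight1}
\E_sH_\ell(\pi_sZ)\le\tfrac12H_\ell(Z)+\e\ell .
\end{equation}
Then $Z$ can be coupled with a discrete random triple $\cW=(z_0,B,\Delta)$ such that $Z\in z_0+e^\Delta(B\times B)$ and
\[
\E\Delta\ll\sqrt\e\,\ell,\qquad I(Z;\cW)\ll\sqrt\e\,\ell,\qquad 2\E v(B)\le H_\ell(Z)+O(\sqrt\e\,\ell).
\]
Here $\Delta\ge0$, and $B\subset W$ is a symmetric convex body of diameter $O_\e(1)$ containing the $\delta$-ball.
\end{thm}

\begin{proof}
Replace $Z$ by the centre of $[Z]_\ell$, and put $H_0=H(Z)/2$. We absorb terms $O_\e(1)$ into $\e\ell$. By \eqref{eq:two} and \eqref{eq:tight1}, $H_\ell(\pi_sZ)\ge H_0-O(\e\ell)$ for every $s\in[0,1]$. So the means of $H_\ell(\pi_sZ)$ over $[0,\frac13]$ and over $[\frac23,1]$ are both $H_0+O(\e\ell)$. Fix $s_0\in[0,\frac13]$ with $H_\ell(\pi_{s_0}Z)=H_0+O(\e\ell)$.

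Let $s_1,s_2,\dots$ be independent and uniform in $[\frac23,1]$. Define a stationary Markov chain as follows. The state $Z_0$ has the law of $Z$. The state $Z_i$ is drawn from that law conditioned on $[\pi_{s_i}Z_i]_\ell=[\pi_{s_i}Z_{i-1}]_\ell$. Let $X_i$ be the centre of $[\pi_{s_0}Z_i]_\ell$, and put $D_i=X_i-X_{i-1}$ and $t_i=(s_0-s_i)^{-1}$. Then
\begin{equation}\label{eq:step}
Z_i-Z_{i-1}=t_i(-s_iD_i,D_i)+O(\delta).
\end{equation}
Set $B_n=[-\delta,\delta]^d+\sum_{i\le n}[-1,1]D_i$.

\emph{Step 1: the bodies $B_n$ are not too large.} Let $1\le n\le\e^{-1/2}$ and $\mathbf s=(s_1,\dots,s_n)$. Each $X_i$ has entropy $H_0+O(\e\ell)$. Given $\mathbf s$ and $Z_0,\dots,Z_{i-1}$, its entropy is still at least $H(Z)-\E H_\ell(\pi_{s_i}Z)-O(1)\ge H_0-O(\e\ell)$, by \eqref{eq:two}. Hence $I(\mathbf s;Z_0,X_1,\dots,X_n)\ll n\e\ell$. Since $H(Z_n|X_n)\le H_0+O(\e\ell)$, we get
\[
I(\mathbf s;Z_0,X_1,\dots,X_n,Z_n)\le H_0+O(\sqrt\e\,\ell).
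\]
By \eqref{eq:step}, these data determine the $D_i$ and a ball of radius $O(n\delta)$ containing $\sum t_iD_i$. The $t_i$ are independent with bounded densities. For fixed vectors $D_i$, the probability that $\sum t_iD_i$ lies in a given such ball is therefore
\[
\ll_n\ \min_{J\subset\{1,\dots,n\}}\ \delta^{|J|}\Big|\bigwedge_{i\in J}D_i\Big|^{-1}\ \ll_n\ e^{-v(B_n)}.
\]
The last inequality is the formula for the volume of a zonotope. By (E3), $\E v(B_n)\le H_0+O(\sqrt\e\,\ell)$.

\emph{Step 2: the chain forgets its past in two steps.} For independent $s,s'$ uniform in $[\frac23,1]$, the chain rule and \eqref{eq:two} give
\[
H(Z_{n+2}\,|\,Z_n,s_{n+1},s_{n+2})=\E H\big([\pi_{s'}Z]_\ell\,\big|\,[\pi_sZ]_\ell\big)+\E H\big(Z\,\big|\,[\pi_{s'}Z]_\ell\big)\ge2H_0-O(\e\ell).
\]
By the Markov property, $I(Z_{n+2};Z_0,\dots,Z_n)\ll\e\ell$.

\emph{Step 3: the choice of $n$.} The sequence $v(B_n)$ is nondecreasing and $O(\ell)$. So some $n\le\e^{-1/2}$ has $\E(v(B_{n+2})-v(B_n))\ll\sqrt\e\,\ell$. Nested symmetric convex bodies $B\subset B'$ satisfy $B'\subset C(\mathrm{vol}\,B'/\mathrm{vol}\,B)B$. By \eqref{eq:step}, we get $Z_{n+2}\in Z_0+e^\Delta(B_n\times B_n)$ for an integer $\Delta=v(B_{n+2})-v(B_n)+O_\e(1)$. Since $H(\Delta)=O(\log\ell)$, the theorem follows on taking $Z=Z_{n+2}$ and $\cW=(Z_0,B_n,\Delta)$.
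\end{proof}

\begin{cor}\label{cor:count-cells}
In the setting of Theorem~\ref{thm:inverse}, let $\pi$ be a linear map of norm $O(1)$, and let $0\le\ell'\le\ell$. Let $N$ be the logarithm of the $e^{-\ell'}$-covering number of $\pi(B\times B)$. Then $\E|\iota_{\ell'}(\pi Z)-N|\ll\sqrt\e\,\ell$.
\end{cor}

\begin{proof}
Given $\cW$, the variable $[\pi Z]_{\ell'}$ takes at most $e^{N+O(\Delta+1)}$ values. Given this value too, $[Z]_\ell$ takes at most $e^{2v(B)-N+O(\Delta+1)}$ values. Indeed, differences of points in one fibre lie in a bounded dilate of the central fibre, and a bounded dilate of $B\times B$ contains a translate of the central fibre over each cube met by $\pi(B\times B)$.

The sum of these two conditional information functions has mean at least $H([Z]_\ell|\cW)\ge2\E v(B)-O(\sqrt\e\,\ell)$. By (E1), each is therefore within $O(\sqrt\e\,\ell)$ of its upper bound in $L^1$. By (E2), we may drop the conditioning on $\cW$.
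\end{proof}

Now suppose that $d=2r+k$ with $r\ge1$, that $\Rel\subset W$ has dimension $k$, and that $D=2d$. Under one more near equality, positive entropy modulo Rel at coarse scales forces full entropy at fine scales.

\begin{prop}\label{prop:dichotomy}
Let $(E_s)$ be $(\e,C_\e)$-transverse, and let $\ell$ be large in terms of $\e$ and $C_\e$. Suppose that $Z$ satisfies \eqref{eq:tight1} and
\begin{equation}\label{eq:tight2}
\E_sH_\ell(\pi_sZ\bmod E_s)\le\tfrac14H_\ell(\bar Z)+\tfrac12\big(H_\ell(Z)-H_\ell(\bar Z)\big)+\e\ell .
\end{equation}
Then
\[
\E\min\Big\{\iota_{\ell/2}(\bar Z),\ \big|\iota_\ell(Z)-\iota_{\ell/2}(Z)-D\ell/2\big|\Big\}\ll\sqrt\e\,\ell .
\]
\end{prop}

\begin{proof}
We omit bounded errors. By John's theorem, we may treat $B$ and $\bar B$ as ellipsoids. Write their semi-axes as $\delta e^{b_i}$ and $\delta e^{c_i}$, where
\[
\ell\ge b_1\ge\dots\ge b_d\ge0,\qquad c_1\ge\dots\ge c_{2r}\ge b_d .
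\]
We have $v(B\bmod E_s)=v(B)-v(B\cap E_s)$. So Corollary~\ref{cor:count-cells} turns \eqref{eq:tight2} into
\begin{equation}\label{eq:section}
\E\,\E_s\big(\tfrac12v(\bar B)-v(B\cap E_s)\big)\le O(\sqrt\e\,\ell).
\end{equation}

Let $W'$ be the preimage of the span of the $r$ longest axes of $\bar B$. Let $\phi$ be dual to the shortest axis of $B$. For $s$ outside a set of measure $\e$, the map $E_s\to W/W'$ has bounded inverse, so the $i$-th semi-axis of $B\cap E_s$ is at most $\delta e^{c_{r+i}}$. For the same $s$, the bound on $\phi|_{E_s}$ shows that the last semi-axis is at most $\delta e^{b_d}$. Therefore
\[
\tfrac12v(\bar B)-v(B\cap E_s)\ \ge\ \tfrac12\sum_{i\le r}(c_i-c_{2r+1-i})+(c_{2r}-b_d)\ \ge\ \tfrac12(c_1-b_d).
\]
By \eqref{eq:section}, $\E(c_1-b_d)\ll\sqrt\e\,\ell$.

By Corollary~\ref{cor:count-cells}, the two quantities in the minimum are within $O(\sqrt\e\,\ell)$ in $L^1$ of $2\sum(c_i-\ell/2)^+$ and $2\sum(\ell/2-b_i)^+$ respectively. The smaller of these is at most $2d(c_1-b_d)$.
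\end{proof}

\section{Proof of the Key Dimension Proposition}\label{sec:profile}

We assume $D>0$. As before, $(Q,h,z)$ are the coordinates of the point $Y$ in \eqref{eq:Y}.

\subsection{Transporting entropy}\label{sec:transport}
Let $g=g_mu(s)$, and let $(Q',h',z')$ be the coordinates of $gY$. We choose positive parameters, all fixed multiples of $n$, as follows. Here $C_0$ is a large constant.
\begin{itemize}
\item If $r\ge1$, we require $C_0m\le a_0\le a/2$ and $a\le b$, and we put $a_1=a$.
\item If $r=0$, we require $m<a=b$, and we put $a_0=3a$ and $a_1=5a$.
\end{itemize}
Set
\[
\cG=(Q,[h]_{a_0}),\qquad\Omega_s=(Q',[h']_{a_1},[z']_{a,b}).
\]
A \emph{coarse cell} is a level set of $(\cG,[z]_{a_0})$ if $r\ge1$, and of $\cG$ if $r=0$. For each coarse cell, pick a $\mu$-typical base point $y_*$ in the corresponding coordinate box. Use $dz$ to identify the space of $z$-coordinates with $V_{y_*}$. The maps $\pi_s$ and the subspaces $S_j$ and $E_s$ are always taken at $y_*$.

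\begin{lem}\label{lem:transport}\leavevmode
\begin{enumerate}
\item The pair $(Q,\Omega_s)$ determines the coarse cell up to $O(1)$ choices. If two points of a coarse cell have the same $\Omega_s$, then the difference $v\in V_{y_*}$ of their $z$-coordinates satisfies $|gv|\ll e^{-a}$ and $|g\bar v|\ll e^{-b}$.
\item For every $s\in[0,1]$, we have $\cH(\nu_{t+m};a,b)\ge I(\Omega_s;z\,|\,\cG)-o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r\ge1$. Level sets of $\Omega_s$ have diameter $O(e^{2m-a})$, which gives the first claim. On the $O(e^{-a_0})$-ball about $y_*$, the map $g$ is linear in period coordinates. It induces a map $z'=\Phi(z)$ that preserves the foliation $\bar z=\mathrm{const}$, and $(D\Phi)^{\pm1}$ and $D^2\Phi$ are $O(e^{Cm})$. Since $C_0$ is large,
\[
\Phi(z_1)-\Phi(z_2)=(1+o(1))\,D\Phi(z_*)(z_1-z_2),
\]
where the matrix $1+o(1)$ preserves $V^{\rel}$. As $D\Phi(z_*)\circ dz=dz'\circ g$ on $V_{y_*}$, (1) follows.

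Let $r=0$, so that $V=V^{\rel}$. If $y_1$ and $y_2$ have the same $\Omega_s$, then $gy_2=\xi(gy_1+v')$ with $\xi\in G$, $\|\xi-1\|\ll e^{-5a}$ and $|v'|\ll e^{-a}$. Hence $y_2=g^{-1}\xi g\,(y_1+g^{-1}v')$, and both displacements are small. So $h_2=h_1+O(e^{-3a})$ and $h_1(z_2-z_1)=g^{-1}v'$. This gives (1), because the identification with $V_{y_*}$ is $z\mapsto h_*z$.

In both cases, two points with the same $(Q,z,\Omega_s)$ differ by an element $g^{-1}\xi g$ with $\|\xi-1\|\ll e^{-a_1}$. Since $G$ is unimodular, Lemma~\ref{lem:smooth}(2) gives $H(\Omega_s|Q,z)\ge3a_1-o(n)$. Lemma~\ref{lem:smooth}(1) gives $H(\Omega_s|Q)\le\cH(\nu_{t+m};a,b)+3a_1+o(n)$. Subtracting bounds $I(\Omega_s;z|Q)$. Finally, $I(\Omega_s;z|\cG)\le I(\Omega_s;z|Q)+H(\cG|Q,\Omega_s)$, and the last term is $o(n)$ by (1).
\end{proof}

We bound the mutual information from below by the chain rule. Let $\cD_p,\dots,\cD_1$ be successively finer discretizations of $z$. Suppose that $(\cG,\Omega_s)$ determines $\cD_p$. Suppose also that, for $j<p$, a variable $\cP_j$ is determined by $(\cG,\cD_j)$ and also by $(\cG,\cD_{j+1},\Omega_s)$. In each case we allow $O_\e(e^{C\e n})$ choices and an exceptional event of probability $O(\e)$. Expanding $I(\Omega_s;\cD_1|\cG)$ gives
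\begin{equation}\label{eq:chain}
\cH(\nu_{t+m};a,b)\ge H(\cD_p\,|\,\cG)+\sum_{j<p}\E_sH(\cP_j\,|\,\cG,\cD_{j+1})-O(\e n)-o(n).
\end{equation}

\subsection{The entropy profile}
For a bounded measurable function $\phi$ on $[1,\infty)$, let $\Lim\phi$ be the limit of $(\log R)^{-1}\int_1^R\phi(n)\,dn/n$ along a fixed ultrafilter as $R\to\infty$. This mean is invariant under dilations of $n$. For $t<0$ and $0\le a\le b$, define
\[
F(t;a,b)=\Lim\ n^{-1}\cH(\nu_{tn};an,bn).
\]
Then $0\le F\le Db$. Also $F$ is uniformly Lipschitz in $(a,b)$ and homogeneous of degree one in $(t,a,b)$. Submodularity of entropy gives $\partial_a\partial_bF\le0$ as a distribution.

For $t<0$, any limit of the logarithmic averages of $\nu_{tn}$ is $AU$-invariant. It equals $\mu$, by \eqref{eq:tight} and Theorem~\ref{thm:EMM}(1). If $r\ge1$, the base point $y_*$ is $o(1)$-close to $Y$. So when $Y$ is built from $\nu_{tn}$, every open set $O$ satisfies
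\begin{equation}\label{eq:base}
\Lim\P(y_*\in O)\ge\mu(O).
\end{equation}
Under $\Lim$ we may therefore apply Proposition~\ref{prop:good} at $y_*$, and let $\e\to0$ afterwards.

\begin{prop}\label{prop:profile}
The function $F$ is nondecreasing in $t$. There are constants $\beta,\gamma$ such that
\[
\lim_{t\to-\infty}F(t;a,b)=\beta a+\gamma b\qquad(0\le a\le b).
\]
\end{prop}

\begin{proof}
Let $r\ge1$, and in \S\ref{sec:transport} assume also that $b-a\ge C_0m$. Take
\[
\cD_j=[z]_{a+\sgn(\chi_j)m,\ b+\chi_jm},\qquad\cP_j=[\bar z\bmod\bar S_j]_{b+\chi_jm}.
\]
For the index with $\chi_j>0>\chi_{j+1}$, adjoin $[\pi_sz^{\rel}]_{a+m}$ to $\cP_j$.

For $v$ as in Lemma~\ref{lem:transport}(1), we have $|\bar v|\ll e^{Cm-b}$, so $|gv^{\rel}|\ll e^{-a}$. Since $\Rel$ is trivial, this means that $|v^{\rel}|\ll e^{m-a}$ and $|\pi_sv^{\rel}|\ll e^{-m-a}$. Together with Proposition~\ref{prop:good}(1) for $\bar V$, this verifies the hypotheses of \eqref{eq:chain}.

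Apply \eqref{eq:subbar} to the rescaled conditional laws of $\bar z$. At the special index, also apply \eqref{eq:half} to $z^{\rel}$, conditioned further on $[\bar z]_{b+\chi_jm}$. Up to negligible errors, the $j$-th summand of \eqref{eq:chain} is then at least $\theta_jH(\cD_j|\cG,\cD_{j+1})$. Sum by parts, noting that $4r(\theta_j-\theta_{j-1})$ is the multiplicity of $\chi_j$ in $\bar V$, where $\theta_0=0$. With Lemma~\ref{lem:smooth}(3), we obtain
\begin{equation}\label{eq:heat}
F(t+m;a,b)\ge\E\,F\big(t;\ a+\epsilon m,\ b+(\epsilon+\lambda)m\big)
\end{equation}
whenever $t+m<0$ and $0<2C_0m\le\min(a,b-a)$. Here $\epsilon=\pm1$ is a fair sign, and $\lambda$ is an independent uniform choice among the $2r$ exponents of $\bar W$. Both have mean zero.

If $r=0$, then $F$ does not depend on $b$. We take $\cD_2=[z]_{a-m}$, $\cD_1=[z]_{a+m}$ and $\cP_1=[\pi_sz]_{a+m}$, and get \eqref{eq:heat} from \eqref{eq:half}.

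Let $0<a<b$ and $t<t'<0$. Iterate \eqref{eq:heat} $N$ times with $m=(t'-t)/N$. As $N\to\infty$, the resulting mean zero walk stays within $o(1)$ of $(a,b)$ with probability tending to one. Hence $F(t';a,b)\ge F(t;a,b)$. By continuity, this holds for all $0\le a\le b$.

The limit $F_\infty(a,b)$ as $t\to-\infty$ thus exists. It is Lipschitz and homogeneous of degree one, which finishes the case $r=0$. For $r\ge1$ we work with distributions on $0<a<b$. Let $\varrho=-\partial_a\partial_bF_\infty$, a nonnegative measure. Homogeneity gives $\partial_a^2F_\infty=(b/a)\varrho$ and $\partial_b^2F_\infty=(a/b)\varrho$. Letting $m\to0$ in \eqref{eq:heat} for $F_\infty$ gives
\[
0\ge\big(\partial_a^2+2\partial_a\partial_b+(1+\E\lambda^2)\partial_b^2\big)F_\infty=\Big(\frac ba-2+(1+\E\lambda^2)\frac ab\Big)\varrho .
\]
The factor in front of $\varrho$ is positive. So $\varrho=0$, and $F_\infty$ is linear.
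\end{proof}

\subsection{The limiting profile has full dimension}
It remains to show that
\begin{equation}\label{eq:full}
\beta+\gamma=D .
\end{equation}
Indeed, monotonicity then gives $F(-\frac1{10};1,1)=D$, which implies Proposition~\ref{prop:key}.

From now on $Y$ is built from $\nu_{tn}$. Let $\mathbf M$ be the mean given by $\Lim$ in $n$, followed by an ultrafilter limit as $t\to-\infty$. For a random variable $X$ depending on $(t,n)$, write $X\approx0$ if $\mathbf M\,\P(|X|>\e)=0$ for all $\e>0$. By Proposition~\ref{prop:profile} and Lemma~\ref{lem:smooth}(3), for any fixed $m$,
\begin{equation}\label{eq:means}
\mathbf M\,n^{-1}\cH(\nu_{(t+m)n};an,bn)=\mathbf M\,n^{-1}H([z]_{an,bn}\,|\,\cG)=\beta a+\gamma b .
\end{equation}

\subsubsection{Rank one}
Let $r=0$. In Lemma~\ref{lem:transport} take $a=n/2$ and $m=(\frac12-\e)n$. Then $(\cG,\Omega_s)$ determines $[\pi_sz]_n$ up to $O(e^{k\e n})$ choices. By \eqref{eq:means}, letting $\e\to0$,
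\[
\mathbf M\,n^{-1}\Big(\E_sH([\pi_sz]_n\,|\,\cG)-\tfrac12H([z]_n\,|\,\cG)\Big)\le0 .
\]
By \eqref{eq:half}, the corresponding difference for each value of $\cG$ is at least $-O(1)$. So for every $\e>0$, the law of $z$ given $\cG$ satisfies \eqref{eq:tight1} with $\ell=n$, outside a set of values of $\cG$ whose probability has mean zero.

Apply Theorem~\ref{thm:inverse} to these conditional laws. With Lemma~\ref{lem:smooth}(3), we get $I(z;\cG,\cW\,|\,Q)\ll\sqrt\e\,n$. Let $e^{b_k-n}$ be the shortest semi-axis of $B$. Then $Y$ lies within $O(e^{b_k+\Delta-n})$ of a wall determined by $(\cG,\cW)$. Proposition~\ref{prop:walls} and (E3) give
\[
c_0\,\mathbf M\,n^{-1}\E(n-b_k-\Delta)\le O(\sqrt\e).
\]
Since $v(B)\ge kb_k-O(1)$, Theorem~\ref{thm:inverse} yields $\beta+\gamma\ge2k-O(\sqrt\e)$. This proves \eqref{eq:full}.

\subsubsection{Higher rank}
Let $r\ge1$. Fix $a_0=C_0n\max_j2/(\chi_j-\chi_{j+1})$ and a large integer $i_0$. Apply \eqref{eq:chain} with $b=a$ and
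\[
\cD_j=[z]_{a+\chi_jm},\qquad\cP_j=[z\bmod S_j]_{a+\chi_jm}.
\]
Its hypotheses hold by Lemma~\ref{lem:transport}(1) and Proposition~\ref{prop:good}(1). Divide by $n$ and apply $\mathbf M$. By \eqref{eq:means}, the left side becomes $(\beta+\gamma)a/n$. By \eqref{eq:subfull} and \eqref{eq:means}, the right side is at least
\[
(\beta+\gamma)\frac{a+\chi_pm}n+\frac mn\sum_{j<p}(\chi_j-\chi_{j+1})(\theta_j\gamma+\theta_j'\beta).
\]
This also equals $(\beta+\gamma)a/n$. Indeed, the exponents of $\bar V$ sum to zero, as do those of $V^{\rel}$, and $\beta=0$ if $k=0$. So each use of \eqref{eq:subfull} is an equality in the mean.

For an integer $i\ge i_0$, let $Z$ have the law of $z$ given $(\cG,[z]_{in})$, rescaled to unit size, and put $\ell=2n$. For any $j<p$, we can choose $a$ and $m$ above so that
\[
a+\chi_{j+1}m=in,\qquad a+\chi_jm=(i+2)n .
\]
The quantity
\[
n^{-1}\Big(\E_sH_\ell(Z\bmod S_j)-\theta_jH_\ell(\bar Z)-\theta_j'\big(H_\ell(Z)-H_\ell(\bar Z)\big)\Big)
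\]
is a bounded function of $(\cG,[z]_{in})$. We have just seen that its mean is zero. Its negative part is $\approx0$ by \eqref{eq:subfull} and \eqref{eq:base}. So the quantity itself is $\approx0$.

For the two indices in \eqref{eq:twoindices}, this gives the hypotheses \eqref{eq:tight1} and \eqref{eq:tight2} of Proposition~\ref{prop:dichotomy}. Transversality comes from Proposition~\ref{prop:good}(3). Put
\[
\alpha_i=n^{-1}\iota\big([\bar z]_{(i+1)n}\,\big|\,\cG,[z]_{in}\big),\qquad
d_i=n^{-1}\iota\big([z]_{(i+1)n}\,\big|\,\cG,[z]_{in}\big).
\]
Proposition~\ref{prop:dichotomy} and (E1) give, respectively,
\begin{equation}\label{eq:propagate}
\min\{\alpha_i,|d_{i+1}-D|\}\approx0,\qquad(d_i-\alpha_i-2k)^+\approx0\qquad(i\ge i_0).
\end{equation}

Next let $\alpha_i'=n^{-1}\iota([\bar z]_{(i+1)n}\,|\,Q,[\bar z]_{in})$. By \eqref{eq:means}, both $\alpha_i$ and $\alpha_i'$ have mean $\gamma$. So $\alpha_i-\alpha_i'\approx0$ by (E2).

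Fix an integer $i_1>i_0$ with $c_0i_1-Di_0\ge2$. The level sets of $\bar z$ are walls. By Proposition~\ref{prop:walls} and (E1), with probability $1-o(1)$,
\[
\sum_{i_0\le i<i_1}\alpha_i'=n^{-1}\big(\iota([\bar z]_{i_1n}|Q)-\iota([\bar z]_{i_0n}|Q)\big)\ge\tfrac32 .
\]
Thus, outside an event whose probability has mean zero, $\alpha_i\ge1/i_1$ for some $i\in[i_0,i_1)$. By the first relation in \eqref{eq:propagate}, $d_{i+1}$ is then close to $D$. By the second, $\alpha_{i+1}$ is at least about $D-2k=4r$, so the argument repeats at $i+1$. After at most $i_1$ repetitions we get $d_{i_1}-D\approx0$. The variable $d_{i_1}$ is nonnegative with mean $\beta+\gamma\le D$. This proves \eqref{eq:full}, and with it Proposition~\ref{prop:key} and Theorem~\ref{thm:A}.\qed

\section{Twist Tori, Counting, and Proof of Theorem~\ref{thm:B}}\label{sec:applications}

Let $\rho$ be a $U$-invariant probability measure on a stratum. It is an average of unit horocycle arcs. So Theorem~\ref{thm:A} and dominated convergence give
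\begin{equation}\label{eq:Uinv}
(g_t)_*\rho\longrightarrow\int\mu_{\overline{Gy}}\,d\rho(y)\qquad(t\to\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The parametrization of $\T(\omega)$ by twist parameters is affine in period coordinates. The preimage of an affine invariant submanifold is therefore closed, and is locally a finite union of affine subspaces. By connectedness, it is either null or everything.

There are countably many affine invariant submanifolds. So almost every $y\in\T(\omega)$ lies only in those that contain $\T(\omega)$. For such $y$ we have $\overline{Gy}=\M$. Now apply \eqref{eq:Uinv}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mirz}]
By passing to orientation double covers, \eqref{eq:Uinv} also holds on strata of quadratic differentials. The conjugacy of Calderon and Farre identifies the lifted hyperbolic twist tori with the $g_t$-translates of a flat twist torus in such a stratum. By \eqref{eq:Uinv}, the flat measures converge to a $G$-invariant probability measure.

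By \cite[Theorem 1.3]{CF}, convergence to such a measure within a stratum pulls back under the conjugacy. So the hyperbolic measures converge as $L\to\infty$. By \cite[Theorem 1.2]{CF}, they converge to the conjectured measure outside a set of times of density zero, which identifies the limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:count}]
Applying Theorem~\ref{thm:A} to other points of $Gx$ gives equidistribution of the pushes of every horocycle segment in $Gx$. For $|\theta|<\pi/2$, the rotation $r_\theta$ satisfies
\[
g_tr_\theta=\begin{pmatrix}1&0\\e^{-2t}\tan\theta&1\end{pmatrix}g_{\log\cos\theta}\,g_t\,u(-\tan\theta).
\]
Cutting the circle into short arcs, we see that the circles $g_t\,\mathrm{SO}(2)x$ equidistribute to $\mu_\M$.

Eskin and Masur \cite{EMa} reduce quadratic asymptotics to the convergence of the averages of Siegel--Veech transforms over these circles. They also prove that the transforms are uniformly integrable over the circles, for every $x$. The transform of a function in $C_c(\R^2\setminus\{0\})$ is continuous at $\mu_\M$-almost every point of $\M$, so its averages converge. This is the argument of \cite[Corollary 1.5]{Fo2}, now with no exceptional radii. The constants are positive by Masur's lower bound \cite{Ma}.
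\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
List the proper orbit closures in $\M$ as $\cN_1,\cN_2,\dots$, and put $\cN_0=\emptyset$. Let $f_i$ be their Margulis functions. Suppose the theorem fails for $\psi$ and $\e$. Then, for each $j$, its conclusion fails at arbitrarily large times on some compact set disjoint from $\cN_1,\dots,\cN_j$. So we can choose a failing pair $(y_j,t_j)$ with $t_j\ge2j$ such that
\[
\rho_j=\int_0^1\delta_{g_{t_j-j}u(s)y_j}\,ds
\]
satisfies $\rho_j(f_i)\le2b_{f_i}$ for all $i\le j$.

Along a subsequence, $\rho_j$ converges to a probability measure that vanishes on every $\cN_i$. By Skorokhod's theorem, there are random points $x_j$ with laws $\rho_j$ that converge almost surely to a point with dense orbit. Theorem~\ref{thm:A} gives
\[
\int\!\!\int_0^1\psi(g_ju(s)y)\,ds\,d\rho_j(y)\longrightarrow\mu_\M(\psi).
\]
For $s\in[0,1]$, the measure $u(s)_*\rho_j$ is within $O(e^{-2j})$ of $\rho_j$ in total variation. Hence $\int_0^1\psi(g_{t_j}u(s)y_j)\,ds\to\mu_\M(\psi)$, a contradiction.
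\end{proof}

\begin{thebibliography}{AAEKMU}
\bibitem[AAEKMU]{AAEKMU} H.~Al-Saqban, P.~Apisa, A.~Erchenko, O.~Khalil, S.~Mirzadeh, C.~Uyanik, \emph{Exceptional directions for the Teichm\"uller geodesic flow and Hausdorff dimension}, arXiv:1711.10542.
\bibitem[AEM]{AEM} A.~Avila, A.~Eskin, M.~M\"oller, \emph{Symplectic and isometric $\mathrm{SL}(2,\R)$-invariant subbundles of the Hodge bundle}, J. Reine Angew. Math. 732 (2017).
\bibitem[AG]{AG} A.~Avila, S.~Gou\"ezel, \emph{Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow}, Ann. of Math. 178 (2013).
\bibitem[BSW]{BSW} M.~Bainbridge, J.~Smillie, B.~Weiss, \emph{Horocycle dynamics: new invariants and eigenform loci in the stratum $\mathcal H(1,1)$}, arXiv:1603.00808.
\bibitem[BH1]{BH1} T.~B\'enard, W.~He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).
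\bibitem[BH2]{BH2} T.~B\'enard, W.~He, \emph{Effective Brascamp--Lieb inequalities}, arXiv:2511.11091.
\bibitem[Bo]{Bo} J.~Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem[BFLM]{BFLM} J.~Bourgain, A.~Furman, E.~Lindenstrauss, S.~Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
\bibitem[CF]{CF} A.~Calderon, J.~Farre, \emph{On Mirzakhani's twist torus conjecture}, arXiv:2405.12106.
\bibitem[CE]{CE} J.~Chaika, A.~Eskin, \emph{Every flat surface is Birkhoff and Oseledets generic in almost every direction}, J. Mod. Dyn. 9 (2015).
\bibitem[CK]{CK} J.~Chaika, O.~Khalil, \emph{Veech surfaces and expanding twist tori on moduli spaces of Abelian differentials}, arXiv:2507.09775.
\bibitem[CWY]{CWY} J.~Chaika, B.~Weiss, F.~Ygouf, \emph{Horocycle dynamics in rank one invariant subvarieties I: weak measure classification and equidistribution}, arXiv:2301.12419.
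\bibitem[EMV]{EMV} M.~Einsiedler, G.~Margulis, A.~Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
\bibitem[EFW]{EFW} A.~Eskin, S.~Filip, A.~Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018).
\bibitem[EMW]{EMW} A.~Eskin, J.~Marklof, D.~Witte Morris, \emph{Unipotent flows on the space of branched covers of Veech surfaces}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[EMa]{EMa} A.~Eskin, H.~Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem[EMS]{EMS} A.~Eskin, H.~Masur, M.~Schmoll, \emph{Billiards in rectangles with barriers}, Duke Math. J. 118 (2003).
\bibitem[EM]{EM} A.~Eskin, M.~Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
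\bibitem[EMM]{EMM} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem[Fi1]{Fi1} S.~Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).
\bibitem[Fi2]{Fi2} S.~Filip, \emph{Zero Lyapunov exponents and monodromy of the Kontsevich--Zorich cocycle}, Duke Math. J. 166 (2017).
\bibitem[Fo1]{Fo1} G.~Forni, \emph{Deviation of ergodic averages for area-preserving flows on surfaces of higher genus}, Ann. of Math. 155 (2002).
\bibitem[Fo2]{Fo2} G.~Forni, \emph{Limits of geodesic push-forwards of horocycle invariant measures}, arXiv:1908.11037.
\bibitem[GM]{GM} I.~Goldsheid, G.~Margulis, \emph{Lyapunov indices of a product of random matrices}, Russian Math. Surveys 44 (1989).
\bibitem[Ho]{Ho} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
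\bibitem[Lin]{Lin} Z.~Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.
\bibitem[LMW]{LMW} E.~Lindenstrauss, A.~Mohammadi, Z.~Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.
\bibitem[Ma]{Ma} H.~Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic Functions and Moduli I, Springer (1988).
\bibitem[Ra]{Ra} M.~Ratner, \emph{The rate of mixing for geodesic and horocycle flows}, Ergodic Theory Dynam. Systems 7 (1987).
\bibitem[Sa]{Sa} A.~Sanchez, \emph{Effective equidistribution of large dimensional measures on affine invariant submanifolds}, arXiv:2306.06740.
\bibitem[Ve]{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
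\bibitem[Wr]{Wr} A.~Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).
\end{thebibliography}

\end{document}
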